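\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\sfa}{\mathsf a}\newcommand{\sfd}{\mathsf d}\newcommand{\sfe}{\mathsf e}
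\newcommand{\sfB}{\mathsf B}\newcommand{\sfH}{\mathsf H}\newcommand{\sfK}{\mathsf K}
\newcommand{\sfL}{\mathsf L}\newcommand{\sfM}{\mathsf M}\newcommand{\sfT}{\mathsf T}
\newcommand{\sfW}{\mathsf W}
\newcommand{\bX}{\mathbf X}\newcommand{\bc}{\mathbf c}\newcommand{\bw}{\mathbf w}
\newcommand{\ff}{\mathfrak f}\newcommand{\hs}{\hat\sigma}\newcommand{\dd}{\mathrm d}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step}~#1.}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title[Airy spectrum of layered Ising models]
{Area-tilted walks and the Airy spectrum of layered Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising model on $\bbZ^d$ with coupling $\beta$ in two lattice directions, a weak coupling $J$ in the others, and a weak field $h\ge0$. For every $\beta$ above the planar critical value, we show that the bottom of the spectrum of the transfer matrix is governed, uniformly in the volume, by two ordered walks under the area tilt $\lambda=2m_*h+4(d-2)m_*^2J$. The $k$-th mass equals $2\tau+(\sinh\tau)^{-1/3}\alpha_k\lambda^{2/3}+O(\lambda)$, where $m_*$ and $\tau$ are the planar magnetization and surface tension and $-\alpha_k$ is the $k$-th zero of the Airy function. These masses are isolated poles of the infinite-volume two-point function, and we compute their residues. We also prove a Weyl law for the levels below $4\tau$. In particular, at zero field the three-dimensional model has arbitrarily many stable particles when $J$ is small.
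\end{abstract}
\maketitle

\section{Introduction}

Ordered random walks penalized by an area serve as effective descriptions of low-temperature interfaces. Under a small linear tilt $\lambda$, they live on the scales $\lambda^{-1/3}$ in space and $\lambda^{-2/3}$ in time. Their limits are Ferrari--Spohn diffusions~\cite{FS}, built from the eigenfunctions of an Airy operator. This was proved by Ioffe, Shlosman and Velenik~\cite{ISV} for one walk and by Ioffe, Velenik and Wachtel~\cite{IVW} for several; a solvable case goes back to~\cite{AS}. The question behind these works is whether lattice spin systems obey the same description. There are now positive answers for interfaces produced by boundary conditions, with a tilt that vanishes as the box grows: see~\cite{IOSV} for Ising prewetting and~\cite{CKL,CL,CHKS} for level lines of random surfaces.

\smallskip
Physicists expect the same mechanism to determine the \emph{bulk} spectrum. In the ordered phase of the planar Ising model, correlations are carried by two domain walls, or kinks, and a field $h$ penalizes the area between them. McCoy and Wu~\cite{MW} predicted in 1978, in the scaling limit, that the two-kink continuum then breaks into bound states located by the zeros of the Airy function. See~\cite{FZ} for refinements and~\cite{Rut} for the quantum chain. In higher dimensions no field should be needed: if planar layers are weakly coupled, the neighbouring layers supply the tilt. This is the usual picture of quasi-one-dimensional magnets~\cite{CT}, in which the sequence of bound states has been observed~\cite{Col}. Bound states of the isotropic three-dimensional model are discussed in~\cite{CHPZ}. The derivations of the Airy law discard the states with more than two kinks, and they replace the neighbouring layers by a mean field.

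Rigorous results on the particle spectrum of non-solvable Ising models come mostly from expansions at extreme temperatures~\cite{Sch,BF} and from Ornstein--Zernike theory, which describes the lowest mass; see~\cite{Ott} for $h\ne0$. We know of no published proof of the Airy law, or of the exponent $2/3$, for the masses of an Ising model in any dimension.

\smallskip
In this paper we prove the Airy law in every dimension $d\ge2$ and at every temperature at which a single layer is ordered. The main case is $d\ge3$ at zero field. Theorem~\ref{thm:A} concerns the transfer matrix and Theorem~\ref{thm:B} the two-point function on $\bbZ^d$. Both are stated in Subsection~\ref{sub:result}, after the limiting objects have been introduced in Section~\ref{sec:airy}.

\smallskip
The perturbation is singular. Its norm is proportional to the volume, and its effect on two kinks grows with their distance. We remove the volume by writing the leading eigenvector as an exponential and conjugating by it, an idea taken from Kirkwood and Thomas~\cite{KT} and Yarotsky~\cite{Yar}, who perturb product states. Here the exponential is formed in the exterior algebra of kinks, on which the planar transfer matrix acts as a homomorphism. This is why $\beta$ need not be large. The area tilt is kept in the unperturbed evolution, where it absorbs the errors that grow with the distance. Subsection~\ref{sub:structure} lays out the argument.

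\section{The Airy operator and two ordered walks}\label{sec:airy}

\subsection{One kink}
Fix $\beta>\beta_c=\frac12\log(1+\sqrt2)$ and set $A_\beta=\sinh2\beta+1/\sinh2\beta>2$. The kink energy $\gamma>0$, the surface tension $\tau$ and the spontaneous magnetization $m_*$ of the planar model are given by~\cite{SML,Yang}
\begin{equation}\label{eq:gamma}
\cosh\gamma(p)=A_\beta-\cos p,\qquad \tau=\gamma(0),\qquad m_*=\bigl(1-(\sinh2\beta)^{-4}\bigr)^{1/8}.
\end{equation}
One has $\gamma(p)=\frac1{2\pi}\int_{-\pi}^{\pi}\log\bigl(2(A_\beta-\cos p-\cos q)\bigr)\dd q$. Hence, apart from its constant term, $-\gamma$ is a power series in $\cos p$ with positive coefficients. It follows that
\[
e^{-\gamma(p)}=e^{-\tau}\,\bbE e^{ip\xi},
\]
where $\xi$ is a symmetric random variable with support $\bbZ$, exponential tails and variance $\gamma''(0)=1/\sinh\tau$.

\subsection{The Airy operator}
On the half-line, with Dirichlet condition at $0$, consider
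\[
\sfL=\frac1{\sinh\tau}\frac{\dd^2}{\dd x^2}-x .
\]
Let $-\alpha_1>-\alpha_2>\cdots$ be the zeros of $\Ai$. The spectrum of $\sfL$ is simple, and its normalized eigenfunctions are rescaled shifts of $\Ai$. They satisfy
\begin{equation}\label{eq:airy}
\sfL\varphi_k=-\sfe_k\varphi_k,\qquad \sfe_k=(\sinh\tau)^{-1/3}\alpha_k,\qquad \varphi_k'(0)^2=\sinh\tau .
\end{equation}
For the last identity, multiply the equation by $\varphi_k'$ and integrate. The numbers $\sfe_k-\sfe_1$ are the relaxation rates of the Ferrari--Spohn diffusion associated with $\sfL$.

\subsection{Two walks under an area tilt}
We identify functions of $r\in\{1,\dots,L-1\}$ with odd $2L$-periodic functions on $\bbZ$. For real $P$, let $\cQ_P$ be the convolution operator with symbol $e^{-\gamma_P}$, where $\gamma_P(p)=\gamma(P/2+p)+\gamma(P/2-p)$. Its restriction to odd functions is the Karlin--McGregor kernel of two kinks with total momentum $P$, written in terms of their distance $r$. The tilted kernel is
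\begin{equation}\label{eq:K}
\sfK_P=\cQ_P\,e^{-\lambda r}.
\end{equation}
It is similar to a symmetric matrix with eigenvalues in $(0,1)$. The convergence of such kernels to the semigroup of $\sfL$ is a basic step in~\cite{ISV,IVW}. We need a quantitative version in $\ell^1$. Throughout, $\delta=\lambda^{1/3}$ and $\langle\cdot,\cdot\rangle$ is the standard bilinear pairing.

\begin{proposition}\label{prop:walk}
Fix $k\ge1$ and a compact set $\Omega\subset\bbC\setminus\{\sfe_1,\sfe_2,\dots\}$. Let $g$ satisfy $\sum_r|g(r)|e^{cr}\le C$ with fixed $c,C>0$. The following estimates hold uniformly for $\lambda$ small and $L\ge L_0(\lambda)$.

\noindent\textbf{(a)} The $k$-th largest eigenvalue of $\sfK_0$ is $\zeta_k=e^{-2\tau}(1-\delta^2\sfe_k+O(\lambda))$.

\noindent\textbf{(b)} For $\zeta=e^{-2\tau}(1-\delta^2\sfe)$ with $\sfe\in\Omega$, the resolvent $R=(\zeta-\sfK_0)^{-1}$ satisfies
\[
\|R\|_{1\to1}=O(\delta^{-2}),\qquad\|Rg\|_1=O(\delta^{-1}),\qquad\|R^{T}g\|_\infty=O(1).
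\]
\textbf{(c)} The residue of $\langle g,Rg\rangle$ at $\zeta_k$ is $\lambda\sinh\tau\,\bigl(\sum_r rg(r)\bigr)^2+O(\lambda^{4/3})$.

\noindent\textbf{(d)} As $\lambda\to0$, $\lambda\Tr\sfK_P^k\to\frac1{2\pi}\int_{-\pi}^\pi\int_0^\infty e^{-k(\gamma_P(p)+x)}\,\dd x\,\dd p$, uniformly in $P$.
\end{proposition}

\section{The Ising model with weakly coupled layers}\label{sec:model}

\subsection{The model}
Let $d\ge2$. Write the points of $\bbZ^d$ as $(t,x)$, with $x=(j,n)\in\bbZ\times\bbZ^{d-2}$. A \emph{layer} is a plane on which $n$ is constant. The formal weight of a configuration $\sigma\in\{\pm1\}^{\bbZ^d}$ is
\[
\exp\Bigl(\beta\sum_{\substack{u\sim u'\\ \text{same layer}}}\sigma_u\sigma_{u'}+J\sum_{\substack{u\sim u'\\ \text{different layers}}}\sigma_u\sigma_{u'}+h\sum_u\sigma_u\Bigr).
\]
We denote the plus state by $\langle\cdot\rangle^+$ and its covariances by $\langle\cdot\,;\cdot\rangle^+$. Fix $J_0,h_0\ge0$ with $h_0+(d-2)J_0>0$, and take $(J,h)=\varepsilon(J_0,h_0)$ with $\varepsilon>0$ small. The area tilt is
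\begin{equation}\label{eq:lambda}
\lambda=2m_*h+4(d-2)m_*^2J .
\end{equation}

\subsection{The transfer matrix}
Let $\bbT=(\bbZ/L\bbZ)^{d-1}$ and $V=L^{d-1}$. Let $\sfT$ be the symmetric transfer matrix, in the direction $t$, of the model on $\bbZ\times\bbT$, and let $\langle\cdot\rangle_L$ be the Gibbs state on this cylinder. The matrix $\sfT$ is positive definite and commutes with the translations of $\bbT$. If $h=0$, it also commutes with the global spin flip. In that case we restrict it either to even or to odd functions; Theorem~\ref{thm:A} holds for both choices.

Let $\Lambda$ be the largest eigenvalue. We remove one copy of it, and write the remaining eigenvalues of momentum $P=(P_1,\dots,P_{d-1})$, with multiplicity, as $\Lambda e^{-E_k(P)}$, where $E_1(P)\le E_2(P)\le\cdots$. Here $P_1$ is the momentum along the layers.

\subsection{The results}\label{sub:result}
Constants $c,C,\dots$ may depend on $\beta,d,J_0,h_0$, but not on $\varepsilon$ or $L$.

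\begin{bigthm}\label{thm:A}
Let $\beta>\beta_c$.

\noindent\textbf{(a)} For every $k\ge1$ there is $C_k$ such that, for all sufficiently small $\varepsilon$,
\[
\limsup_{L\to\infty}\ \max_{P:\,P_1=0}\ \bigl|E_k(P)-2\tau-\sfe_k\lambda^{2/3}\bigr|\le C_k\lambda .
\]
\textbf{(b)} For every $E<4\tau$,
\[
\lim_{\varepsilon\downarrow0}\ \limsup_{L\to\infty}\ \max_P\ \Bigl|\lambda\,\#\{k:E_k(P)\le E\}-\frac1{2\pi}\int_{-\pi}^\pi\bigl(E-\gamma_{P_1}(p)\bigr)_+\dd p\Bigr|=0 .
\]
\end{bigthm}

\begin{bigthm}\label{thm:B}
Let $\beta>\beta_c$ and let $\varepsilon$ be small. There is a finite positive measure $\rho$ on $(0,\infty)$ such that
\[
\sum_{y\in\bbZ^{d-1}}\langle\sigma_0;\sigma_{(t,y)}\rangle^+=\int e^{-Et}\rho(\dd E),\qquad t\ge1 .
\]
On $(0,4\tau-C\lambda)$, it consists of finitely many atoms $M_1<M_2<\cdots$. For every fixed $k$, the $k$-th atom exists when $\varepsilon$ is small enough, and
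\begin{equation}\label{eq:main}
M_k=2\tau+\frac{\alpha_k\,\lambda^{2/3}}{(\sinh\tau)^{1/3}}+O(\lambda),\qquad
\rho(\{M_k\})=\frac{m_*^2\,\lambda}{4\sinh^3\tau}+O(\lambda^{4/3}).
\end{equation}
Moreover, $M_1=-\lim_{t\to\infty}t^{-1}\log\langle\sigma_0;\sigma_{(t,0)}\rangle^+$.
\end{bigthm}

\begin{remark}
All these masses lie below the two-particle threshold $2M_1$, and in this sense the particles are stable. For $d=3$ and $h=0$, one has $\lambda=4m_*^2J$. For $d=2$, one has $\lambda=2m_*h$, and \eqref{eq:main} is the lattice form of the prediction of~\cite{MW}. Our constants are not uniform as $\beta\downarrow\beta_c$, so we make no claim about the continuum limit.
\end{remark}

From now on, $\varepsilon$ is small and $L\ge L_0(\varepsilon)$ is large.

\subsection{Kinks and the corresponding notation}\label{sub:notation}
A configuration on $\bbT$ is described by its set $I$ of minus spins. Let $e_I$ be the corresponding unit vector, and write $\psi=\sum_I\psi(I)e_I$. Functions of $I$ act as diagonal operators. In particular, $Z_x$ is the spin at $x$, and $Z_b=\prod_{x\in b}Z_x$. We say that $I$ has a \emph{kink} at $(j,n)$ if it contains exactly one of $(j,n)$ and $(j+1,n)$. The number of kinks is $N(I)$.

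Let $\cG$ be the algebra generated by anticommuting elements $\eta_{j,n}$, $j\in\bbZ$, and central elements $X_n$, where $n$ runs over the layers, subject to
\[
X_n^2=1,\qquad \eta_{j+L,n}=-X_n\eta_{j,n}.
\]
The monomials in the $X_n$ and the $\eta_{j,n}$ with $0\le j<L$ form a basis, which we declare orthonormal. We identify
\[
e_I=\prod_n X_n^{\mathbf 1\{(0,n)\in I\}}\,\eta_{j_1,n}\cdots\eta_{j_{2q},n},
\]
where $0\le j_1<\dots<j_{2q}<L$ are the kinks of $I$ in layer $n$. The state space becomes the commutative subalgebra $\cA\subset\cG$ of elements that are even in each layer. The following facts are read off from the definitions.
\begin{itemize}
\item $e_\emptyset=1$, and $e_Ie_{I'}=\pm e_{I\sd I'}$ unless $I$ and $I'$ share a kink, in which case the product vanishes.
\item $X_n$ flips layer $n$, and $\bX=\prod_nX_n$ is the global flip.
\item The translations $S^y:e_I\mapsto e_{I+y}$ are the automorphisms that shift the indices of the generators. For $0<r<L$, the product $\eta_{j,n}\eta_{j+r,n}$ is $e_I$ for the \emph{arc} $I=\{j+1,\dots,j+r\}\times\{n\}$.
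\item Each $Z_x$ is an automorphism of $\cA$. The automorphism $Z_{(0,n)}$ extends to $\cG$: it changes the sign of $X_n$ and fixes the other $X$'s and the $\eta$'s with $0\le j<L$.
\end{itemize}
Let $c^*_{j,n}$ be left multiplication by $\eta_{j,n}$. Its adjoint $c_{j,n}$ is an antiderivation. We write $c^\sharp$ for either of them. Let $\Gamma$ be the algebra homomorphism defined by
\[
\Gamma X_n=X_n,\qquad\Gamma\eta_{j,n}=e^{-\tau}\,\bbE\,\eta_{j+\xi,n}.
\]

For a monomial $\mu\in\cG$, let $N(\mu)$ be its degree in the $\eta$'s. Define $I(\mu)\subset\bbT$ by letting $I(X_n)$ be layer $n$, $I(\eta_{j,n})=\{1,\dots,j\}\times\{n\}$ for $0\le j<L$, and $I(\mu\mu')=I(\mu)\sd I(\mu')$. Then $I(e_I)=I$. Distances on $\bbT$ are graph distances, and $|x|=\dist(x,0)$. The size
\[
\sfd_x(I)=|I|+\diam(I\cup\{x\})
\]
is subadditive under $\sd$. For $0<z\le1$ and real $\theta$, set
\begin{equation}\label{eq:norm}
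\|\psi\|_{z,\theta}=\sum_\mu|\psi(\mu)|\,z^{N(\mu)}\exp\bigl(\theta|I(\mu)|+\theta_+\diam(I(\mu)\cup\{0\})\bigr).
\end{equation}
For $\theta>0$ this norm measures localization near the origin. For $\theta\le0$ it is translation invariant on $\cA$.

\subsection{Structure of the argument}\label{sub:structure}\

\step{1} (Free kinks.) Consider a single layer at zero field, with transfer matrix $\sfT_0$, and drop the index $n$. A \emph{word} is a product $\bw=c^\sharp_{j_1}\cdots c^\sharp_{j_{2q}}$ with $q\ge0$ and $j_i\in\bbZ$. We set $|\bw|=\sum_i|j_i|$. The next statement is all that we use of the exact solution.

\begin{proposition}\label{prop:free}
There are $\kappa_0,C_0>0$ and, for each large $L$, a real orthogonal map $\cU$ commuting with $X$ and with translations, such that the following holds with $\hs_j=\cU^{-1}Z_j\cU$.

\noindent\textbf{(a)} $\cU^{-1}\sfT_0\,\cU$ is a positive multiple of $e^{\varsigma_LX}\Gamma$, where $|\varsigma_L|\le C_0e^{-\kappa_0L}$.

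\noindent\textbf{(b)} $\hs_0=Z_0\sum_\bw a_\bw\bw$, and the sum of $|a_\bw|e^{\kappa_0|\bw|}$ over the words with $2q$ letters is at most $C_0^q/q!$.

\noindent\textbf{(c)} The kink-free part of $\hs_01$ is a number $m\in[0,1]$. The two-kink part of $\sum_j\hs_j1$ is $\sum_{r=1}^{L-1}g(r)\sum_{j=0}^{L-1}\eta_j\eta_{j+r}$, where $\sum_r|g(r)|e^{\kappa_0r}\le C$. As $L\to\infty$,
\begin{equation}\label{eq:ff}
m\to m_*,\qquad\Bigl(\sum_r rg(r)\Bigr)^2\to\frac{m_*^2}{4\sinh^4\tau}.
\end{equation}
\end{proposition}

Fix $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:kappa}
32\kappa\le\kappa_0\qquad\text{and}\qquad\bbE e^{17\kappa|\xi|}\le e^{\tau/4}.
\end{equation}
In the proofs we define $\lambda$ by \eqref{eq:lambda} with $m$ in place of $m_*$. This is harmless, since $L\to\infty$ first.

Let $\cB$ consist of the sites of $\bbT$ (if $h>0$) and the bonds of $\bbT$ between different layers (if $J>0$). Set $J_b=h$ or $J_b=J$ accordingly, so that $c\lambda\le J_b\le C\lambda$. We apply $\cU$ in every layer. Up to a positive factor, $\sfT$ is then similar to
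\begin{equation}\label{eq:That}
\hat\sfT=e^{\varsigma_L\sum_nX_n}\,\Gamma\,e^{\sfH},\qquad\text{where }\ \sfH=\sum_{b\in\cB}J_b\hs_b,\quad\hs_b=\prod_{x\in b}\hs_x .
\end{equation}
The similarity respects the symmetries and turns $Z_x$ into $\hs_x$. Call $b$ \emph{odd} for $I$ if $|b\cap I|$ is odd, and define the area functional
\[
\ell(I)=\frac2\lambda\sum_{b\in\cB\text{ odd for }I}J_b\,m^{|b|}.
\]
It is subadditive under $\sd$. Also $\ell(I)\le|I|$, with equality if $I$ lies in one layer.

Call $I$ \emph{trivial} if $N(I)=\ell(I)=0$, and let $\cC$ be the span of the corresponding $e_I$. Thus $\cC=\bbC$ if $h>0$, and $\cC=\bbC+\bbC\bX$ if $h=0$. Multiplication by an element of $\cC$ commutes with $\sfH$ and $\Gamma$. Let $\cX$ be the span of the arcs and, if $h=0$, of their complements in $\bbT$. Let $\cY$ be the span of all other $e_I$, so that $\cA=\cC\oplus\cX\oplus\cY$. Then
\begin{equation}\label{eq:Y}
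e_I\in\cY\quad\Longrightarrow\quad N(I)\ge4\ \text{ or }\ \ell(I)\ge cL .
\end{equation}
Indeed, if $N(I)\le2$, all layers but at most one are constant. If $h>0$, one of them lies in $I$. If $h=0$, two adjacent ones have opposite signs, because a torus with one vertex removed is connected.

\step{2} (The leading eigenvector.) Exponentials of vectors are taken in the algebra $\cA$.

\begin{proposition}\label{prop:ground}
There exist $z_1>0$, independent of $\varepsilon$ and $L$, and smooth paths of real translation-invariant elements $v_s\in\cA$ and $\bc_s\in\cC$, $0\le s\le1$, with $\bc_0=0$ and
\begin{gather}
e^{s\sfH}e^{v_0}=e^{\bc_s+v_s},\qquad v_0=\Gamma v_1+\varsigma_L\sum_nX_n,\label{eq:fixed}\\
\sum_{I\ni0}|v_s(I)|\,z_1^{N(I)}e^{4\kappa\sfd_0(I)}\le C\lambda .\label{eq:vsmall}
\end{gather}
The coefficient $\varsigma$ of $\bX$ in $\bc_1$ tends to $0$ as $L\to\infty$. (It is zero if $h>0$.)
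\end{proposition}

\step{3} (Triangular form.) For $s\le s'$, define $U_{s,s'}$ and $\cL$ by
\begin{equation}\label{eq:U}
e^{(s'-s)\sfH}\bigl(e^{\bc_s+v_s}\psi\bigr)=e^{\bc_{s'}+v_{s'}}\,U_{s,s'}\psi,\qquad\cL=\Gamma U_{0,1}.
\end{equation}
Since $\Gamma$ is a homomorphism, \eqref{eq:fixed} gives
\begin{equation}\label{eq:similar}
\hat\sfT(e^{v_0}\psi)=e^{\bc_1}e^{v_0}\,\cL\psi .
\end{equation}
The operator $\cL$ fixes $1$, and it commutes with translations and with multiplication by $\cC$.

\begin{proposition}\label{prop:tri}
There are $z\in(0,z_1]$ and $C_1$, independent of $\varepsilon$ and $L$, and an operator $\cL^\uparrow$ with the following properties. The difference $\cL^\uparrow-\Gamma e^{-\lambda\ell}$ strictly increases the number of kinks. Writing $\|\cdot\|_\theta=\|\cdot\|_{z,\theta}$, for all $I$ and $|\theta|\le3\kappa$,
\begin{align}
\|\cL e_I\|_0&\le e^{-(\tau-C_1\lambda)N(I)-\lambda\ell(I)/2}\,\|e_I\|_0,\label{eq:L0}\\
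\|\cL e_I\|_\theta&\le e^{-2\tau N(I)/3-\lambda\ell(I)/2}\,\|e_I\|_\theta,\label{eq:Ltheta}\\
\|(\cL-\cL^\uparrow)e_I\|_\theta&\le C\lambda\,e^{-\lambda\ell(I)/4}\,\|e_I\|_\theta,\label{eq:Lup}\\
\|(\cL-\Gamma)e_I\|_\theta&\le C\lambda\,(N(I)+\ell(I))\,\|e_I\|_\theta.\label{eq:LG}
\end{align}
\end{proposition}

So, up to an error $O(\lambda)$ that is uniform in the volume, $\cL$ is triangular in the number of kinks, and its diagonal blocks are Karlin--McGregor kernels with an area tilt. By \eqref{eq:Y} and \eqref{eq:Ltheta}, $\cL$ is a contraction in each of these norms, and it contracts by $e^{-\tau}$ on $\cA/\cC$. In view of \eqref{eq:similar}, \emph{the numbers $e^{-E_k(P)}$ are the eigenvalues of $\cL$ on $\cA/\cC$}, in the sector of the given momentum and parity.

\step{4} (Clustering.) For an operator $A$, write $A^v=e^{-v}Ae^{v}$, where $e^{\pm v}$ act by multiplication. By Step~3, the limit
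\[
\omega(\psi)=\lim_{t\to\infty}(\cL^t\psi)(\emptyset)
\]
exists and is invariant under $\cL$ and translations. Set $\sfM=\sum_x\hs_x$ and $\bar m=\omega(\hs_0^{v_0}1)$.

\begin{proposition}\label{prop:cluster}
For $\psi\in\cA$ and $\theta=\pm\kappa$,
\begin{gather}
\sum_{y\in\bbT}e^{\theta_+|y|}\,\bigl|\omega(\hs_y^{v_0}\psi)-\bar m\,\omega(\psi)\bigr|\le C\|\psi\|_\theta,\label{eq:cl1}\\
\bigl|\omega(\sfM^{v_0}\psi)-V\bar m\,\omega(\psi)-\langle\sfM1-Vm,\psi\rangle\bigr|\le C\lambda\|\psi\|_{-\kappa}.\label{eq:cl2}
\end{gather}
\end{proposition}

\step{5} (Reduction to two walks.) A Schur complement eliminates $\cY$ and leaves the operator $\sfK_{P_1}+O(\lambda)$ on $\cX$. The error is smaller than the spacing $\lambda^{2/3}$ of the Airy levels. Both theorems then follow from Proposition~\ref{prop:walk}.

\subsection{Organization of the proofs}
Proposition~\ref{prop:ground} is proved in Section~\ref{sec:ground}, and Propositions~\ref{prop:tri} and~\ref{prop:cluster} in Section~\ref{sec:linear}. Sections~\ref{sec:A} and~\ref{sec:B} carry out Step~5. Propositions~\ref{prop:free} and~\ref{prop:walk} do not involve the interacting model and are proved in the appendices.

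\section{Proof of Proposition~\ref{prop:ground}}\label{sec:ground}

\subsection{Preliminary estimates}
The vector $e^{\tau N(I)}\Gamma e_I$ is the average of the monomial obtained by moving the kinks of $I$ by independent steps $\xi_i$. This monomial is $0$ or $\pm e_{I'}$ with $N(I')=N(I)$. With $\Xi=\sum_i|\xi_i|$,
\begin{equation}\label{eq:move}
\begin{gathered}
|I|\text{ and }\ell(I)\text{ change by at most }\Xi,\\
\diam I\text{ and }\diam(I\cup\{0\})\text{ grow by at most }\Xi .
\end{gathered}
\end{equation}
By \eqref{eq:kappa}, it follows that for $|\theta|\le8\kappa$,
\begin{equation}\label{eq:Gamma}
\|\Gamma\psi\|_{z,0}\le\|\psi\|_{ze^{-\tau},0},\qquad\|\Gamma\psi\|_{z,\theta}\le\|\psi\|_{ze^{-3\tau/4},\theta}.
\end{equation}

Now let $0<z\le1$ and $0\le\theta\le8\kappa$. For an operator $A$ on $\cG$ and a translation-invariant $v\in\cA$, define
\begin{align*}
\tn{A}&=\max_\mu\sum_{\mu'}|\langle\mu',A\mu\rangle|\,z^{N(\mu')-N(\mu)}e^{\theta\sfd_0(I(\mu)\sd I(\mu'))},\\
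[v]=[v]_{z,\theta}&=\frac1V\sum_I|v(I)|\,z^{N(I)}e^{\theta(|I|+\diam I)}.
\end{align*}
The norm $\tn\cdot$ is submultiplicative. It equals $\|\psi\|_{z,\theta}$ on multiplication by $\psi$, and $\|A1\|_{z,\theta}\le\tn A$. Set
\[
G_b(v)=\hs_b^v1,\qquad u_b=Z_bv-v=-2\sum_{I:\ b\text{ odd for }I}v(I)e_I .
\]

\begin{lemma}\label{lem:spin}
Let $b\ni0$ be a site or a bond between layers. Let $v\in\cA$ be translation invariant, with $[Nv]\le1$ and $\|u_b\|_{z,\theta}\le1$. Then $\hs_b^v=\sum_\bw A_\bw(v)$, where $\bw$ runs over words in the layers of $b$, and
\begin{gather}
\sum_\bw e^{8\kappa|\bw|}\tn{A_\bw(v)}\le C_z,\label{eq:A1}\\
\sum_\bw e^{8\kappa|\bw|}\tn{A_\bw(v)-A_\bw(0)}\le C_z\bigl(\|u_b\|_{z,\theta}+[Nv]\bigr),\label{eq:A2}\\
\|G_b(v)-m^{|b|}(1+u_b)\|_{z,\theta}\le\|u_b\|_{z,\theta}^2+Cz^2+C_z[Nv].\label{eq:G}
\end{gather}
Here $C$ does not depend on $z$, and $C_z$ is bounded for $z$ away from $0$. If $I$ has no kink within distance $|\bw|+1$ of the origin, then
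\begin{equation}\label{eq:local}
A_\bw(v)(e_I\psi)=(Z_be_I)\,A_\bw(v)\psi .
\end{equation}
\end{lemma}

\begin{proof}
Operators in different layers commute on $\cA$. So $\hs_b=Z_b\sum a_\bw\bw$, with the bound of Proposition~\ref{prop:free}(b) and $2C_0$ in place of $C_0$. Since $Z_b$ is an automorphism and $c_{j,n}$ an antiderivation,
\[
Z_b^v=e^{u_b}Z_b,\qquad(c^*_{j,n})^v=c^*_{j,n},\qquad c_{j,n}^v=c_{j,n}+(c_{j,n}v),
\]
where $(c_{j,n}v)$ acts by left multiplication. Put $A_\bw(v)=a_\bw e^{u_b}Z_b\bw^v$. Each factor of $\bw^v$ commutes with multiplication by $e_I$, unless $I$ has a kink at its position. This gives \eqref{eq:local}.

By translation invariance, $[Nv]$ is the weighted sum of $|v(I)|$ over the sets $I$ with a kink at one given position. If $n$ is a layer of $b$, then $\sfd_0(I(\eta_{j,n}))\le2|j|+1$, and a set with a kink at $(j,n)$ is within distance $|j|+2$ of the origin. Therefore
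\[
\tn{c^\sharp_{j,n}}\le Cz^{-1}e^{2\theta|j|},\qquad\|c_{j,n}v\|_{z,\theta}\le Cz^{-1}e^{3\theta|j|}[Nv].
\]
For a word with $2q$ letters, we obtain
\[
\tn{\bw^v}\le(C/z)^{2q}e^{24\kappa|\bw|},\qquad\tn{\bw^v-\bw}\le[Nv]\,(C/z)^{2q}e^{24\kappa|\bw|}.
\]
We have $\tn{Z_b}=1$, and the factor $1/q!$ makes the sums converge for every $z$. This proves \eqref{eq:A1} and \eqref{eq:A2}.

Finally, $\hs_b1-m^{|b|}$ has bounded norm at $z=1$, and all its terms have at least two kinks. Hence $G_b(v)=e^{u_b}(m^{|b|}+\phi)$ with $\|\phi\|_{z,\theta}\le Cz^2+C_z[Nv]$. Expanding the exponential gives \eqref{eq:G}.
\end{proof}

We need \eqref{eq:G} for paths as well. Let $a=\tau/4$ and $z_s=ze^{-as}$. For objects depending on $s\in[0,s_0]\subset[0,1]$, define starred norms by replacing $z$ with $z_s$ and taking the supremum over $s$ \emph{in each term} of the sum. For example,
\[
[v]^*=\frac1V\sum_I\ \sup_{s\le s_0}\bigl(|v_s(I)|z_s^{N(I)}\bigr)\,e^{\theta(|I|+\diam I)}.
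\]
The starred operator norm is again submultiplicative, and the bounds on single letters persist. So the proof of Lemma~\ref{lem:spin} applies to starred norms without change.

\subsection{The fixed point}
Take $\theta=8\kappa$ and put $D=\ell+aN/\lambda$. By \eqref{eq:Y}, for $L$ large,
\begin{equation}\label{eq:D}
\lambda D(I)\ge2a\quad\text{for every non-trivial }I .
\end{equation}
Let $\mathfrak B$ be the compact convex set of real translation-invariant $v\in\cX\oplus\cY$ with $[Dv]_{z,\theta}\le\varrho$. The small constants $\varrho$ and $z$ are chosen below. Given $v_0\in\mathfrak B$, solve
\begin{equation}\label{eq:flow}
\frac{\dd}{\dd s}(\bc_s+v_s)=\sum_{b\in\cB}J_bG_b(v_s),\qquad v_s\in\cX\oplus\cY,\quad\bc_s\in\cC,\quad\bc_0=0 .
\end{equation}
This is a smooth finite-dimensional equation. As long as the solution exists, it is real and translation invariant, and $e^{\bc_s+v_s}=e^{s\sfH}e^{v_0}$.

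By the definition of $\ell$, one has $\sum_bJ_bm^{|b|}u_b=-\lambda\ell v$. Set
\[
F_s=\sum_{b\in\cB}J_b\bigl(G_b(v_s)-m^{|b|}(1+Z_bv_s-v_s)\bigr).
\]
For non-trivial $I$, the function $y_s=z_s^{N(I)}v_s(I)$ solves $y_s'=-\lambda D(I)y_s+z_s^{N(I)}F_s(I)$. Hence
\begin{equation}\label{eq:duhamel}
D(I)|y_s|\le e^{-s\lambda D(I)}D(I)|y_0|+\lambda^{-1}\sup_{s'\le s}z_{s'}^{N(I)}|F_{s'}(I)| .
\end{equation}
The last term carries no factor $D(I)$. This gain compensates for the unboundedness of the perturbation.

Suppose that $[Dv]^*\le2\varrho$ on $[0,s_0]$. Then $[Nv]^*\le C\lambda$. Every $b\in\cB$ has $V$ translates, each entering $\ell$ with a coefficient at least $c$. So $\|u_b\|^*\le C[\ell v]^*\le C\varrho$ for $b\in\cB$ containing the origin. Since $|I|+\diam I\le\sfd_x(I)$ for all $x$, the starred form of \eqref{eq:G} gives
\begin{equation}\label{eq:F}
\lambda^{-1}[F]^*\le C(\varrho^2+z^2)+C_z\lambda\le\tfrac12(1-e^{-2a})\varrho ,
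\end{equation}
provided we choose first $\varrho$, then $z$, and then $\varepsilon$ small enough. Summing \eqref{eq:duhamel} over $I$ yields $[Dv]^*\le3\varrho/2$. By continuity in $s_0$, the solution exists on $[0,1]$ and obeys this bound there. Using \eqref{eq:duhamel} once more, with \eqref{eq:D} and \eqref{eq:F}, we get
\[
[Dv_1]_{z_1,\theta}\le\tfrac12(1+e^{-2a})\varrho,\qquad z_1=ze^{-a}.
\]

When the kinks move as in \eqref{eq:move}, $D$ grows at most by the factor $1+\lambda\Xi/(2a)\le e^{\kappa\Xi}$. So \eqref{eq:kappa} gives $[D\Gamma v_1]_{z,\theta}\le[Dv_1]_{z_1,\theta}$. Moreover, $[D\varsigma_L\sum_nX_n]_{z,\theta}\le|\varsigma_L|e^{16\kappa L}\to0$. Thus $v_0\mapsto\Gamma v_1+\varsigma_L\sum_nX_n$ maps $\mathfrak B$ continuously into itself. Brouwer's theorem provides a fixed point, which satisfies \eqref{eq:fixed}.

By \eqref{eq:D}, $[v_s]_{z_1,8\kappa}\le C\lambda$. The left-hand side of \eqref{eq:vsmall} equals $[\,|I|\,v_s]_{z_1,4\kappa}$, so \eqref{eq:vsmall} follows. Finally, \eqref{eq:flow} and the bound $\|G_b(v)\|^*\le C$ for $b\ni0$ give $|\varsigma|\le CVe^{-8\kappa V}$. \qed

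\section{Proof of Propositions~\ref{prop:tri} and~\ref{prop:cluster}}\label{sec:linear}

In this section, $z\le z_1$ is a new small constant, and $z'\in[ze^{-\tau},z]$. We apply Lemma~\ref{lem:spin} to $v_s$ with parameters $(z',4\kappa)$. By \eqref{eq:vsmall}, $\|u_b\|_{z',4\kappa}+[Nv_s]\le C\lambda$ for every site or bond $b\ni0$, whether or not it belongs to $\cB$. So the right-hand side of \eqref{eq:A2} is at most $C_z\lambda$. For the translate of $b$ by $x$, the lemma holds on $\cA$ with $\sfd_x$ in place of $\sfd_0$.

\subsection{Proof of Proposition~\ref{prop:tri}}
Differentiating \eqref{eq:U} gives $\partial_{s'}U_{s,s'}=\cD_{s'}U_{s,s'}$, where
\[
\cD_s\psi=\sum_{b\in\cB}J_b\bigl(\hs_b^{v_s}\psi-G_b(v_s)\psi\bigr).
\]
Define
\[
\cD^\uparrow e_I=-2\sum_{b\in\cB\text{ odd for }I}J_b\,G_b(0)\,e_I,\qquad U^\uparrow_{s,s'}=e^{(s'-s)\cD^\uparrow},\qquad\cL^\uparrow=\Gamma U^\uparrow_{0,1}.
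\]
The kink-free part of $G_b(0)$ is $m^{|b|}$. Therefore $\cD^\uparrow+\lambda\ell$ strictly increases $N$, and so does $\cL^\uparrow-\Gamma e^{-\lambda\ell}$.

Let $\|\psi\|=\|e^{\nu\ell}\psi\|_{z',\theta}$, with $|\nu|\le\kappa$ and $|\theta|\le3\kappa$. Write its weight as $(z')^{N(I)}e^{\Phi(I)}$. For $I\ne\emptyset$ and all $I'$ and $x$,
\begin{equation}\label{eq:regular}
\Phi(I\sd I')\le\Phi(I)+4\kappa\bigl(\sfd_x(I')+\dist(x,I)\bigr).
\end{equation}
We claim that, if $z$ is small enough,
\begin{equation}\label{eq:gen}
\|(\cD^\uparrow+\lambda\ell)e_I\|\le\tfrac14\lambda\ell(I)\|e_I\|,\qquad
\|(\cD_s-\cD^\uparrow)e_I\|\le C\lambda\bigl(N(I)+\lambda\ell(I)\bigr)\|e_I\| .
\end{equation}
An odd $b$ meets $I$. So \eqref{eq:regular} and \eqref{eq:G} at $v=0$ bound the first norm by $Cz^2\lambda\ell(I)\|e_I\|$. We fix $z$ such that $Cz^2\le\frac14$. Next, with $v=v_s$,
\[
(\cD_s-\cD^\uparrow)e_I=\sum_{b}J_b\bigl(\hs_b^ve_I-G_b(v)Z_be_I\bigr)-2\sum_{b\text{ odd for }I}J_b\bigl(G_b(v)-G_b(0)\bigr)e_I .
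\]
By \eqref{eq:A2}, the second sum has norm at most $C\lambda^2\ell(I)\|e_I\|$. Expand the first sum into words. By \eqref{eq:local}, a word $\bw$ based at $x$ contributes only if $x$ is within $|\bw|+1$ of a kink of $I$. There are at most $CN(I)(1+|\bw|)^d$ such points. By \eqref{eq:regular}, each contributes at most $C\lambda e^{4\kappa|\bw|}\tn{A_\bw(v)}\,\|e_I\|$. Now \eqref{eq:A1} completes the proof of \eqref{eq:gen}.

In particular, for a suitable $C_1$ and small $\varepsilon$, both $\cD=\cD_s$ and $\cD=\cD^\uparrow$ satisfy
\begin{equation}\label{eq:diss}
\|(\cD+\lambda\ell)e_I\|\le\lambda\bigl(\tfrac12\ell(I)+C_1N(I)\bigr)\|e_I\| .
\end{equation}
We deduce that, for $|\nu|\le\lambda$ and $ze^{-\tau}\le z'\le ze^{-\tau/8}$,
\begin{equation}\label{eq:prop}
\|e^{\nu\ell}U_{s,s'}\psi\|_{z',\theta}\le\|e^{\nu\ell+(s'-s)\lambda(C_1N-\ell/2)}\psi\|_{z',\theta},
\end{equation}
and likewise for $U^\uparrow$. To see this, let $\psi_t=U_{s,t}\psi$, and let $w_t(I)$ be the weight on the right-hand side with $t$ in place of $s$. The bound \eqref{eq:diss} applies to this weight. So the upper right derivative of $\sum_Iw_t(I)|\psi_t(I)|$ is at most
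\[
\sum_Iw_t(I)|\psi_t(I)|\,\lambda\Bigl(-C_1N(I)+\tfrac12\ell(I)-\ell(I)+\tfrac12\ell(I)+C_1N(I)\Bigr)=0 .
\]

The bounds \eqref{eq:L0} and \eqref{eq:Ltheta} follow from \eqref{eq:Gamma} and \eqref{eq:prop}. For the other two, we use
\[
\cL-\cL^\uparrow=\int_0^1\Gamma U_{s,1}(\cD_s-\cD^\uparrow)U^\uparrow_{0,s}\,\dd s,\qquad\cL-\Gamma=\int_0^1\Gamma U_{s,1}\cD_s\,\dd s .
\]
The second identity and \eqref{eq:diss} give \eqref{eq:LG}. In the first, apply \eqref{eq:Gamma}, \eqref{eq:prop}, \eqref{eq:gen} and again \eqref{eq:prop}, from left to right, and use $N+\lambda\ell\le Ce^{\tau N/4+\lambda\ell/4}$. The norm of the integrand applied to $e_I$ is then at most
\[
C\lambda\,e^{(-3\tau/4+\tau/4+C_1\lambda)N(I)}\,e^{(1/4-1/2)\lambda\ell(I)}\,\|e_I\|_\theta .
\]
This proves \eqref{eq:Lup}. \qed

\subsection{Proof of Proposition~\ref{prop:cluster}}
We first record some properties of $\omega$. Let $|\theta|\le3\kappa$. The part of $\cL^t\psi$ in $\cX\oplus\cY$ has norm at most $e^{-\tau t}\|\psi\|_\theta$, and its image under $\cL^\uparrow$ has no component along $1$. Summing \eqref{eq:Lup} over $t$ gives
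\begin{equation}\label{eq:omega}
|\omega(\psi)|\le\|\psi\|_\theta,\qquad|\omega(\psi)-\psi(\emptyset)|\le C\lambda\|\psi\|_\theta .
\end{equation}
If $h>0$, then $\cL^t\psi\to\omega(\psi)$. If $h=0$, then $\cL^t\psi\to\omega(\psi)+\omega(\bX\psi)\bX$, and since $\cL$ is a contraction,
\begin{equation}\label{eq:omegaX}
|\omega(\bX\psi)|\le e^{-\theta V}\|\psi\|_\theta .
\end{equation}

From now on, $\theta=\pm\kappa$. We regard elements of $\cA$ as multiplication operators. Let $A$ be the translate of $A_\bw(v_s)$ by $x$. By \eqref{eq:local}, $[A,e_I]=0$ unless $\dist(x,I)\le|\bw|+2$. There are at most $C|I|(1+|\bw|)^d$ such points $x$, and they satisfy $|x|\le\diam(I\cup\{0\})+|\bw|+2$. The double commutator $[[A,e_I],e_{I'}]$ is symmetric in $I$ and $I'$, so it vanishes unless both sets are that close to $x$. Since $|I\sd I'\sd I''|\ge|I'|-|I|-|I''|$,
\begin{align*}
\|[A,e_{I'}]1\|_{z',-2\kappa}&\le2\tn{A_\bw(v_s)}\,(z')^{N(I')}e^{-2\kappa|I'|},\\
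\|[[A,e_I],e_{I'}]1\|_{z',-2\kappa}&\le4\tn{A_\bw(v_s)}\,(z')^{N(I)+N(I')}e^{2\kappa|I|-2\kappa|I'|}.
\end{align*}
The same statements hold for $A_\bw(v_s)-A_\bw(0)$. Sum the first bound over $x$ and $\bw$, using \eqref{eq:A1}, \eqref{eq:A2} and $|I'|\le Ce^{\kappa|I'|}$. This gives
\begin{equation}\label{eq:comm}
\sum_ye^{\theta_+|y|}\|[\hs_y^{v_0},\psi]1\|_{-2\kappa}\le C\|\psi\|_\theta,\qquad
\|[\sfM^{v_0}-\sfM,\psi]1\|_{-2\kappa}\le C\lambda\|\psi\|_{-\kappa}.
\end{equation}
In the second bound, replace $I$ by $I+y$. At most $C|I||I'|(1+|\bw|)^{2d}$ pairs $(x,y)$ contribute, and for them $|y|\le\diam(I\cup\{0\})+\diam(I'\cup\{0\})+2|\bw|+4$. Hence the bilinear map
\[
\sfB_s(\phi,\psi)=[[\sfH^{v_s},\phi],\psi]1=\cD_s(\phi\psi)-\phi\,\cD_s\psi-\psi\,\cD_s\phi
\]
satisfies
\begin{equation}\label{eq:B}
\sum_ye^{\theta_+|y|}\|\sfB_s(S^y\phi,\psi)\|_{z',-2\kappa}\le C\lambda\|\phi\|_{z',3\kappa}\|\psi\|_{z',\theta}.
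\end{equation}

Differentiating $U_{s,1}\bigl((U_{0,s}\phi)(U_{0,s}\psi)\bigr)$ in $s$ shows that
\[
\sfB(\phi,\psi):=\cL(\phi\psi)-(\cL\phi)(\cL\psi)=\int_0^1\Gamma U_{s,1}\sfB_s(U_{0,s}\phi,U_{0,s}\psi)\,\dd s .
\]
Take $z'=ze^{-\tau/4}$. By \eqref{eq:Gamma} and \eqref{eq:prop}, $U_{0,s}$ is a contraction from the $z$-norms to the $z'$-norms, and $\Gamma U_{s,1}$ is a contraction in the opposite direction. So $\sfB$ obeys \eqref{eq:B} with $z$ in place of $z'$. It vanishes when one of its arguments lies in $\cC$. Since $\omega\circ\cL=\omega$,
\[
\omega(\phi\psi)-\lim_{t\to\infty}\omega\bigl((\cL^t\phi)(\cL^t\psi)\bigr)=\sum_{t\ge0}\omega\bigl(\sfB(\cL^t\phi,\cL^t\psi)\bigr),
\]
and both arguments on the right decay like $e^{-\tau t}$ modulo $\cC$. The limit on the left is $\omega(\phi)\omega(\psi)$, plus $\omega(\bX\phi)\omega(\bX\psi)$ if $h=0$. By \eqref{eq:omegaX}, the extra term is at most $e^{-2\kappa V}\|\phi\|_{3\kappa}\|\psi\|_\theta$. Therefore, for large $L$,
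\begin{equation}\label{eq:cov}
\sum_ye^{\theta_+|y|}\,\bigl|\omega((S^y\phi)\psi)-\omega(\phi)\omega(\psi)\bigr|\le C\lambda\|\phi\|_{3\kappa}\|\psi\|_\theta .
\end{equation}

Now take $\phi=\hs_0^{v_0}1$, so that $\|\phi\|_{3\kappa}\le C$ and $\hs_y^{v_0}\psi=(S^y\phi)\psi+[\hs_y^{v_0},\psi]1$. Then \eqref{eq:cl1} follows from \eqref{eq:omega}, \eqref{eq:comm} and \eqref{eq:cov}. The same bounds give
\[
\omega(\sfM^{v_0}\psi)-V\bar m\,\omega(\psi)=\bigl(\sfM\psi-(\sfM1)\psi\bigr)(\emptyset)+O(\lambda\|\psi\|_{-\kappa}).
\]
The operator $\sfM$ is symmetric, and the kink-free part of $\sfM1$ is $Vm$. So the main term equals $\langle\sfM1-Vm,\psi\rangle$, which proves \eqref{eq:cl2}. \qed

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

\subsection{The Schur complement}
Identify $\cA/\cC$ with $\cX\oplus\cY$. Let $\cL_{\cX\cY}$ be the block of $\cL$ from $\cY$ to $\cX$, and similarly for the other blocks. Fix a momentum $P$ and, if $h=0$, a parity. Put $\chi=1$ if $h>0$, and $\chi=1\pm\bX$ according to the parity if $h=0$. The corresponding sector of $\cX$ has the basis
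\[
\sfa_r=\chi\sum_{(j,n)\in\bbT}e^{iP\cdot(j+r/2,\,n)}\,\eta_{j,n}\eta_{j+r,n},\qquad1\le r\le L-1 .
\]
These vectors have disjoint supports and equal norms. We divide $\|\cdot\|_0$ by this common value, so that on this sector of $\cX$ it becomes the $\ell^1$ norm in $r$.

The formula for $\sfa_r$ makes sense for all $r\in\bbZ$, and it is odd and $2L$-periodic in $r$. If $\xi'$ is an independent copy of $\xi$, then
\[
\Gamma\sfa_r=e^{-2\tau}\,\bbE\bigl[e^{-iP_1(\xi+\xi')/2}\,\sfa_{r+\xi'-\xi}\bigr].
\]
So $\Gamma$ acts as $\cQ_{P_1}$. Since $\ell\,\sfa_r=r\sfa_r$ for $0<r<L$, the operator $\Gamma e^{-\lambda\ell}$ acts as $\sfK=\sfK_{P_1}$.

Let $\zeta_*=e^{-4(\tau-C_1\lambda)}$. Proposition~\ref{prop:tri} and \eqref{eq:Y} give, for $L$ large,
\begin{equation}\label{eq:blocks}
\begin{aligned}
\|(\cL_{\cX\cX}-\sfK)\sfa_r\|&\le C\lambda e^{-\lambda r/4},\qquad&\|\cL_{\cX\cY}\|&\le C\lambda,\\
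\|\cL_{\cY\cX}\sfa_r\|&\le e^{-\lambda r/2},&\|\cL_{\cY\cY}\|&\le\zeta_* .
\end{aligned}
\end{equation}
For $|\zeta|>\zeta_*$, set $\sfW(\zeta)=\cL_{\cX\cX}-\sfK+\cL_{\cX\cY}(\zeta-\cL_{\cY\cY})^{-1}\cL_{\cY\cX}$. Then
\begin{equation}\label{eq:W}
\|\sfW(\zeta)\sfa_r\|\le C\lambda e^{-\lambda r/4}\Bigl(1+\frac1{|\zeta|-\zeta_*}\Bigr).
\end{equation}
By Schur's determinant formula, the numbers $e^{-E_k(P)}$ that exceed $\zeta_*$ are, with multiplicity, the zeros in $\{|\zeta|>\zeta_*\}$ of
\[
\Delta(\zeta)=\det\bigl(1-\zeta^{-1}(\sfK+\sfW(\zeta))\bigr).
\]
In particular, all these zeros are real. By \eqref{eq:L0}, they are at most $e^{-2\tau+2C_1\lambda}$.

\subsection{Proof of Theorem~\ref{thm:A}(a)}\label{sub:Aa}
Let $P_1=0$ and write $\zeta=e^{-2\tau}(1-\delta^2\sfe)$. Constants may now depend on $k$. Draw small disjoint discs around $\sfe_1,\dots,\sfe_k$, whose closures contain no other $\sfe_i$. Let $\Omega$ consist of their boundary circles and of the part of $[-1,\sfe_k]$ outside the open discs. There is no zero of $\Delta$ with $\sfe<-1$.

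On $\Omega$, Proposition~\ref{prop:walk}(b) and \eqref{eq:W} give $\|R\sfW\|_{1\to1}\le C\delta$. So $\det(\zeta-\sfK-s\sfW(\zeta))$ does not vanish there for any $s\in[0,1]$. By the argument principle and Proposition~\ref{prop:walk}(a), each disc contains exactly one zero of $\Delta$, and these are the $k$ largest zeros.

In the $k$-th disc, $(\zeta-\zeta_k)R$ is analytic. By the maximum principle, its norm is at most $C$. If the zero $\zeta$ differs from $\zeta_k$, then $1\le\|R\sfW\|_{1\to1}\le C\lambda/|\zeta-\zeta_k|$. Thus
\[
e^{-E_k(P)}=\zeta_k+O(\lambda)=e^{-2\tau}\bigl(1-\delta^2\sfe_k+O(\lambda)\bigr),
\]
and it remains to take logarithms. \qed

\subsection{Proof of Theorem~\ref{thm:A}(b)}
Hadamard's inequality implies $\log|\det(1-A)|\le\sum_r\|A\sfa_r\|$. Since $\|\sfK\sfa_r\|\le e^{-\lambda r}$, the bound \eqref{eq:W} yields
\begin{equation}\label{eq:det}
\log|\Delta(\zeta)|\le C/\lambda\qquad\text{for }|\zeta|\ge\zeta_*+\lambda .
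\end{equation}
We have $\Delta(\infty)=1$. By Jensen's formula in the variable $1/\zeta$, there are at most $C\lambda^{-2}$ zeros with $|\zeta|\ge\zeta_*+2\lambda$. We record this for later use:
\begin{equation}\label{eq:finite}
\#\{k:E_k(P)\le4\tau-C\lambda\}\le C\lambda^{-2}.
\end{equation}

Now fix $E<E'<4\tau$. It suffices to treat sequences along which $\varepsilon\to0$, $L\ge L_0(\varepsilon)$, and $P_1$ converges. On $O=\{|\zeta|>e^{-E'}\}$, consider the subharmonic functions
\[
f=\lambda\log|\Delta|,\qquad f_0=\lambda\log|\det(1-\zeta^{-1}\sfK)| .
\]
They are uniformly bounded above, as in \eqref{eq:det}, and they are harmonic on the connected set $O\setminus[0,1]$. For $|\zeta|\ge3$, we have $|f_0|\le C\lambda\Tr\sfK\le C$ and
\[
|f-f_0|\le\lambda\int_0^1\bigl|\Tr\bigl((\zeta-\sfK-s\sfW)^{-1}\sfW\bigr)\bigr|\,\dd s\le\lambda\sum_r\|\sfW\sfa_r\|\le C\lambda .
\]
A sequence of subharmonic functions on a connected open set that is uniformly bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem~4.1.9]{Hor}. Subsequential limits of $f$ and $f_0$ are harmonic on $O\setminus[0,1]$ and agree for $|\zeta|>3$. So they agree almost everywhere on $O$.

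Taking Laplacians, we see that $\lambda\sum_k\delta_{e^{-E_k(P)}}$ has the same vague limits on $O$ as $\lambda$ times the eigenvalue counting measure of $\sfK$. By Proposition~\ref{prop:walk}(d) and the method of moments, the latter converges on $(0,1]$ to the image of $\dd x\,\dd p/2\pi$ under $(x,p)\mapsto e^{-\gamma_{P_1}(p)-x}$. This measure has no atoms, and it gives $[e^{-E},1]$ the mass $\frac1{2\pi}\int(E-\gamma_{P_1}(p))_+\dd p$. \qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

We work at $P=0$ and, if $h=0$, in the odd sector. Thus $\chi=1$ if $h>0$, and $\chi=1-\bX$ if $h=0$. Write $v=v_0$ and $\phi=\hs_0^v1$.

\subsection{Passage to infinite volume}
For $t\ge0$,
\begin{equation}\label{eq:twopoint}
\langle\sigma_0\sigma_{(t,y)}\rangle_L=e^{-2\varsigma t}\,\omega\bigl(\hs_y^v\cL^t(\chi\phi)\bigr).
\end{equation}
Indeed, if $h>0$, then by \eqref{eq:similar} the right and left Perron--Frobenius vectors of $\hat\sfT$ are $e^v$ and $e^v\psi\mapsto\omega(\psi)$. If $h=0$, they are even, so they are $e^v(1+\bX)$ and $e^v\psi\mapsto\frac12\omega((1+\bX)\psi)$. In this case $\hs_x$ anticommutes with $\bX$, and the ratio of the values of $e^{\bc_1}$ in the odd and even sectors is $e^{-2\varsigma}$. This gives \eqref{eq:twopoint}. Define
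\begin{gather*}
c_L(t,y)=\omega\bigl(\hs_y^v\cL^t(\chi\phi)\bigr)-\omega(\hs_0^v\chi)\,\omega(\chi\phi),\\
\ff(\psi)=V^{-1}\bigl(\omega(\sfM^v\psi)-\omega(\sfM^v\chi)\,\omega(\psi)\bigr),\qquad\Psi=\chi\,\sfM^v1 .
\end{gather*}
Then $\ff(\chi)=0$, so $\ff(\cL^t\Psi)\to0$ as $t\to\infty$. The spectral theorem for $\sfT$ and \eqref{eq:twopoint} therefore give
\begin{equation}\label{eq:rhoL}
\sum_{y\in\bbT}c_L(t,y)=\ff(\cL^t\Psi)=\sum_{k\ge1}\rho_{k,L}\,e^{-E_k(0)t},\qquad\rho_{k,L}\ge0 .
\end{equation}

Since $\|\cL^t\phi\|_\kappa\le C$, the bound \eqref{eq:cl1} with $\theta=\kappa$ yields
\begin{equation}\label{eq:decay}
|c_L(t,y)|\le Ce^{-\kappa|y|}\qquad\text{uniformly in }t\text{ and }L .
\end{equation}
If $h=0$, we also use here that the terms containing $\bX$ are $O(e^{-\kappa V})$. This follows from \eqref{eq:cl1} with $\theta=-\kappa$, from \eqref{eq:omega}, and from $\|\bX\psi\|_{-\kappa}\le e^{-\kappa V}\|\psi\|_\kappa$.

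Every limit point of $\langle\cdot\rangle_L$ is a translation-invariant Gibbs state on $\bbZ^d$. If $h>0$, the Gibbs state is unique~\cite{LM}. If $h=0$, every translation-invariant Gibbs state is a mixture of the plus and minus states~\cite{Rao}. In both cases, $\langle\sigma_0\sigma_{(t,y)}\rangle_L\to\langle\sigma_0\sigma_{(t,y)}\rangle^+$. Recall that $\varsigma\to0$. The plus state is mixing, so \eqref{eq:decay} forces the constant subtracted in $c_L$ to converge to $(\langle\sigma_0\rangle^+)^2$. Hence $c_L(t,y)\to\langle\sigma_0;\sigma_{(t,y)}\rangle^+$, and the sums over $y$ converge as well.

It follows that the measures $\sum_k\rho_{k,L}\delta_{e^{-E_k(0)}}$ have convergent moments, and so converge weakly on $[0,e^{-\tau}]$. Let $\rho$ be the limit, written in the variable $E$, with any mass at $E=\infty$ discarded. It represents the two-point function as stated. By \eqref{eq:finite}, its restriction to $(0,4\tau-C\lambda)$ consists of at most $C\lambda^{-2}$ atoms. In view of Theorem~\ref{thm:A}(a) and \eqref{eq:ff}, the asymptotics \eqref{eq:main} follow once we prove that, for each fixed $k$,
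\begin{equation}\label{eq:res}
\rho_{k,L}=\lambda\sinh\tau\,\Bigl(\sum_rrg(r)\Bigr)^2+O(\lambda^{4/3}).
\end{equation}

\subsection{Proof of \eqref{eq:res}}
By \eqref{eq:rhoL}, $\rho_{k,L}$ is the integral of $\frac1{2\pi i}\ff((\zeta-\cL)^{-1}\Psi)$ over the $k$-th circle of Subsection~\ref{sub:Aa}. Since $\ff(\chi)=0$, we may work modulo $\cC$. By the block inversion formula, up to a function analytic in $\{|\zeta|>\zeta_*\}$,
\[
\ff\bigl((\zeta-\cL)^{-1}\Psi\bigr)=\bigl\langle f_\zeta,(\zeta-\sfK-\sfW)^{-1}g_\zeta\bigr\rangle,
\]
where
\[
g_\zeta=\Psi_\cX+\cL_{\cX\cY}(\zeta-\cL_{\cY\cY})^{-1}\Psi_\cY,\qquad
f_\zeta(r)=\ff\bigl(\sfa_r+(\zeta-\cL_{\cY\cY})^{-1}\cL_{\cY\cX}\sfa_r\bigr).
\]
We claim that, on the circle,
\begin{equation}\label{eq:fg}
\|g_\zeta-g\|_1\le C\lambda,\qquad\|f_\zeta-g\|_\infty\le C\lambda .
\end{equation}
By Lemma~\ref{lem:spin}, $\|\sfM^v1-\sfM1\|_0\le C\lambda V$ and $\|\sfM1\|_0\le CV$. The part of $\chi\sfM1$ in $\cX$ is $\sum_rg(r)\sfa_r$. With \eqref{eq:blocks}, this gives the first bound.

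For the second, note that $\omega(\sfM^v\chi)-V\bar m\to0$ as $L\to\infty$. So Proposition~\ref{prop:cluster} gives
\[
\ff(\sfa_r)=g(r)+O(\lambda),\qquad|\ff(\psi)|\le CV^{-1}\|\psi\|_{-\kappa}.
\]
Since $\Gamma$ preserves $\cX$ and $\ell(I)\le|I|$, the bound \eqref{eq:LG} yields $\|\cL_{\cY\cX}\sfa_r\|_{-\kappa}\le C\lambda V$, uniformly in $r$. In the norm $\|\cdot\|_{-\kappa}$, the block $\cL_{\cY\cY}$ is bounded by $e^{-8\tau/3}$, by \eqref{eq:Ltheta}, whereas $|\zeta|$ is close to $e^{-2\tau}$. This proves \eqref{eq:fg}.

Write $(\zeta-\sfK-\sfW)^{-1}=R+R\,\sfW(1-R\sfW)^{-1}R$. The operator between the two outer resolvents has norm $O(\delta^3)$ on $\ell^1$. By Proposition~\ref{prop:walk}(b) and \eqref{eq:fg}, $\|Rg_\zeta\|_1\le C\delta^{-1}$ and $\|R^Tf_\zeta\|_\infty\le C$. Hence
\[
\bigl\langle f_\zeta,(\zeta-\sfK-\sfW)^{-1}g_\zeta\bigr\rangle=\langle f_\zeta,Rg_\zeta\rangle+O(\delta^2)=\langle g,Rg\rangle+O(\delta^2).
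\]
The circle has length $O(\delta^2)$, so \eqref{eq:res} follows from Proposition~\ref{prop:walk}(c).

\subsection{The correlation length}
Let $c(t,y)=\langle\sigma_0;\sigma_{(t,y)}\rangle^+\ge0$. The function $c_L(t,\cdot)$ is positive definite, by \eqref{eq:twopoint}, \eqref{eq:rhoL} and the positivity of $\sfT$. So $c(t,y)\le c(t,0)$. Together with \eqref{eq:decay}, this gives, for every $A\ge1$,
\[
c(t,0)\le\int e^{-Et}\rho(\dd E)\le C(At)^{d-1}c(t,0)+Ce^{-\kappa At/2}.
\]
Taking $A$ large shows that $-t^{-1}\log c(t,0)\to M_1$. \qed

\appendix

\section{One layer at zero field}

We prove Proposition~\ref{prop:free}. The diagonalization is that of Schultz, Mattis and Lieb~\cite{SML}, written in kink variables.

\begin{proof}[Proof of (a)]
Let $\tanh\beta^*=e^{-2\beta}$, so that $\tau=2\beta-2\beta^*$ and $\gamma(\pi)=2\beta+2\beta^*$. In the basis of Subsection~\ref{sub:notation}, $Z_jZ_{j+1}=1-2c_j^*c_j$, and the flip of spin $j$ is $(c^*_{j-1}-c_{j-1})(c_j^*+c_j)$. It suffices to check this for $j=1$ and to translate. Thus, up to a positive factor,
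\[
\sfT_0=e^{-\beta N}\exp\Bigl(\beta^*\sum_{j\bmod L}(c^*_{j-1}-c_{j-1})(c_j^*+c_j)\Bigr)e^{-\beta N}.
\]
In the sector $X=\pm1$, use the modes $\hat c_p^*=L^{-1/2}\sum_{j\bmod L}e^{ipj}c_j^*$ with $e^{ipL}=\mp1$, and put $b_p^*=i\hat c_p^*\hat c_{-p}^*$. Then $\sum_jc_j^*c_{j+r}^*=\sum_{0<p<\pi}2\sin(pr)\,b_p^*$, and $\sfT_0$ factorizes over the pairs $\{p,-p\}$.

A mode $p\in\{0,\pi\}$ contributes $1$ if it is empty and $e^{-\gamma(p)}$ if it is occupied. For $0<p<\pi$, extract the factor $e^{-2\beta+2\beta^*\cos p}$. What remains is the identity on the singly occupied states, and it acts on $(1,b_p^*1)$ as
\[
\begin{pmatrix}e^{2\beta}(\cosh2\beta^*-\sinh2\beta^*\cos p)&\sinh2\beta^*\sin p\\ \sinh2\beta^*\sin p&e^{-2\beta}(\cosh2\beta^*+\sinh2\beta^*\cos p)\end{pmatrix}.
\]
This matrix has eigenvalues $e^{\pm\gamma(p)}$. Its first diagonal entry exceeds the second by at least $2\sinh\tau>0$. So its top eigenvector is $(\cos\vartheta(p),\sin\vartheta(p))$, where $\vartheta$ is odd, real-analytic and $2\pi$-periodic. Write $\vartheta(p)=\sum_{r\ge1}2k(r)\sin(pr)$, with $k$ exponentially decaying, and set
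\[
\cK=\sum_{0<p<\pi}\vartheta(p)(b_p^*-b_p)=\sum_{j=-L}^{-1}\sum_{r\ge1}k(r)\bigl(c_j^*c_{j+r}^*-c_{j+r}c_j\bigr).
\]
The last expression is the same in both sectors. It is real and antisymmetric, and it commutes with $X$ and with translations. In each sector, $e^{-\cK}\sfT_0e^{\cK}$ equals $\Gamma$ multiplied by
\[
\exp\Bigl(\frac12\sum_p\bigl(\gamma(p)-2\beta+2\beta^*\cos p\bigr)\Bigr),
\]
where the terms $p=0,\pi$ vanish. The two sums are Riemann sums of the same analytic periodic function, so they differ by $O(e^{-cL})$. We take $\cU=e^\cK$ or $\cU=e^\cK X$, whichever makes $m=\langle1,\hs_01\rangle$ non-negative.
\end{proof}

\begin{proof}[Proof of (b)]
We have $\hs_0=\pm Z_0W(1)$, where $W(s)=e^{-sZ_0\cK Z_0}e^{s\cK}$. This function solves
\[
W'(s)=W(s)Y(s),\qquad Y(s)=e^{-s\cK}(\cK-Z_0\cK Z_0)e^{s\cK}.
\]
Since $Z_0c_j^\sharp Z_0=(-1)^{\lfloor j/L\rfloor}c_j^\sharp$, only the terms of $\cK$ with $j<0\le j+r$ survive in $\cK-Z_0\cK Z_0$. For them, $r=|j|+|j+r|$. Conjugation by $e^{s\cK}$ rotates $(\hat c_p^*,\hat c_{-p})$ by the angle $s\vartheta(p)$. It therefore maps $c_j^\sharp$ to a combination of the $c_{j+r}$ and $c^*_{j+r}$, $r\in\bbZ$, with coefficients $O(e^{-c|r|})$, uniformly in $L$ and $s\in[0,1]$. Hence, for some $\kappa_0,C_0>0$, $Y(s)$ is a combination of two-letter words whose coefficients, weighted by $e^{\kappa_0|\bw|}$, have absolute sum at most $C_0$. The Dyson series of $W(1)$ is the required expansion.
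\end{proof}

\begin{proof}[Proof of (c)]
The operator $X\hs_0$ is real and antisymmetric, so $\langle X,\hs_01\rangle=0$. Thus $\phi_j=\hs_j1-m$ contains only terms with at least two kinks. A word $\bw$ maps $1$ to zero or to $\pm e_I$ with $|I|\le|\bw|$ and $\sfd_0(I)\le2|\bw|$. So (b) gives the bound on $g$, as well as $\|\phi_0\|_{1,\kappa}\le C$. By \eqref{eq:Gamma}, $\|\Gamma^t\phi_0\|_{1,\kappa}\le Ce^{-\tau t}$. A non-empty $I$ has $\sfd_0(I)+\sfd_y(I)\ge|y|$, and therefore
\begin{equation}\label{eq:freedecay}
|\langle\phi_y,\Gamma^t\phi_0\rangle|\le Ce^{-\kappa|y|-\tau t}.
\end{equation}
The Perron--Frobenius vector of $\sfT_0$ is $\cU(1+X)$. So the two-point function on the cylinder equals
\[
e^{-2\varsigma_Lt}\langle\hs_y1,(1-X)\Gamma^t\hs_01\rangle=e^{-2\varsigma_Lt}\bigl(m^2+\langle\phi_y,\Gamma^t\phi_0\rangle+O(e^{-\kappa L})\bigr),
\]
where we used $|I|+|I^c|=L$ for the term with $X$. As $L\to\infty$, it converges to the planar zero-field correlation $\langle\sigma_0\sigma_{(t,y)}\rangle^+$, by~\cite{Rao}. The latter tends to $m_*^2$ as $t\to\infty$, so \eqref{eq:freedecay} implies $m\to m_*$.

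By dominated convergence, $\sum_y\langle\phi_y,\Gamma^t\phi_0\rangle$ tends to $\Sigma(t)=\sum_y\langle\sigma_0;\sigma_{(t,y)}\rangle^+$. Its two-kink part is $\langle g,\cQ_0^tg\rangle$. The rest is $O(e^{-4\tau t})$, because $0\le\Gamma\le e^{-\tau N}$ as a symmetric operator. If $g_\infty$ is a subsequential limit of $g$, we conclude that
\[
\Sigma(t)=\frac1\pi\int_{-\pi}^\pi\Bigl(\sum_rg_\infty(r)\sin pr\Bigr)^2e^{-2t\gamma(p)}\,\dd p+O(e^{-4\tau t}).
\]
We compare this with the form factor expansion of Wu, McCoy, Tracy and Barouch~\cite{WMTB}; see also~\cite{ONGP}. With $\gamma_i=\gamma(p_i)$, it states that $\langle\sigma_0;\sigma_{(t,y)}\rangle^+$ equals
\[
\sum_{q\ge1}\frac{m_*^2}{(2q)!}\int_{[-\pi,\pi]^{2q}}\prod_{i<i'}\biggl(\frac{\sin\frac12(p_i-p_{i'})}{\sinh\frac12(\gamma_i+\gamma_{i'})}\biggr)^2\cos\Bigl(y\sum_ip_i\Bigr)\prod_{i=1}^{2q}\frac{e^{-t\gamma_i}\,\dd p_i}{2\pi\sinh\gamma_i}.
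\]
Every term has a non-negative Fourier transform in $y$. For $q\ge2$, this transform is at most $e^{-4\tau t}$ times its value at $t=0$. Hence
\[
\Sigma(t)=\frac{m_*^2}{4\pi}\int_{-\pi}^\pi\frac{\sin^2p}{\sinh^4\gamma(p)}\,e^{-2t\gamma(p)}\,\dd p+O(e^{-4\tau t}).
\]
Divide both expressions for $\Sigma(t)$ by $\int_{-\pi}^\pi p^2e^{-2t\gamma(p)}\dd p$ and let $t\to\infty$. This gives the second limit in \eqref{eq:ff}.
\end{proof}

\section{Estimates for the tilted walk}

We prove Proposition~\ref{prop:walk}. Let $\cP=e^{2\tau}\cQ_0$. This is the transition operator, acting on odd functions, of a symmetric aperiodic walk $(S_i)$ with exponential tails and variance $2/\sinh\tau$. Let $B=e^{-\lambda r/2}$. Then $e^{2\tau}\sfK_0=\cP B^2=B^{-1}\tilde\sfK B$, where $\tilde\sfK=B\cP B$ is symmetric. In (a)--(c) we drop the factor $e^{-2\tau}$, so that $\zeta=1-\delta^2\sfe$ and $R=(\zeta-\cP B^2)^{-1}$. The symbol of $1-\cP$ is at least $c(1-\cos p)$. For real $w$, this gives
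\begin{equation}\label{eq:form}
\langle w,(1-\tilde\sfK)w\rangle\ge\sum_r(1-e^{-\lambda r})w(r)^2+c\sum_{r=0}^{L-1}\bigl(Bw(r+1)-Bw(r)\bigr)^2 .
\end{equation}

\begin{proof}[Proof of (a)]
The odd extension of $\varphi_k$ has a Lipschitz third derivative, $|x|\varphi_k(x)$ has a Lipschitz first derivative, and both decay superexponentially with their derivatives. Let $f(r)=\delta^{1/2}\varphi_k(\delta r)$. For $L$ large, Taylor's formula gives
\begin{equation}\label{eq:quasi}
\|f\|_2=1+O(\delta),\qquad\|(\tilde\sfK-1+\delta^2\sfe_k)f\|_2\le C\delta^4 .
\end{equation}
So $\tilde\sfK$ has an eigenvalue $1-\delta^2\sfe_k+O(\delta^4)$.

Conversely, let $\delta\to0$, and let $w$ be normalized eigenvectors with eigenvalues $1-\delta^2\sfe$, where $\sfe$ stays bounded. By \eqref{eq:form}, $\|w-Bw\|_2\le C\delta$ and $\sum_{r>A/\delta}w(r)^2\le C(A^{-1}+\delta^2)$. Moreover, the linear interpolations of $x\mapsto\delta^{-1/2}Bw(x/\delta)$ are bounded in $H_0^1(0,\infty)$. They are therefore precompact in $L^2$. Testing the eigenvalue equation against $C_c^\infty(0,\infty)$ shows that each limit point is a normalized Dirichlet eigenfunction of $\sfL$, with eigenvalue $-\lim\sfe$. Orthogonality passes to the limit, and the spectrum of $\sfL$ is simple. Hence the eigenvalues found above are simple, and there are no others with $\sfe$ in a bounded range.
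\end{proof}

\begin{proof}[Proof of (b)]
Let $\tilde R=(\zeta-\tilde\sfK)^{-1}$ and $n=\lceil\delta^{-2}\rceil$. By (a), $\|\tilde R\|_{2\to2}\le C\delta^{-2}$. With $|S|$ denoting the distance from $S$ to $2L\bbZ$,
\[
|\tilde\sfK^n(r,r')|\le\bbE_r\bigl[e^{-\lambda\sum_{0<i<n}|S_i|};\,|S_n|=r'\bigr].
\]
The local limit theorem bounds this by $C\delta$, so $\|\tilde\sfK^n\|_{1\to2}\le C\delta^{1/2}$. By Kolmogorov's inequality, the sum over $r'$ is at most $e^{-\lambda(n-1)r/2}+\min(1,Cn/r^2)$. This function of $r$ has $\ell^2$ norm $O(\delta^{-1/2})$, so $\|\tilde\sfK^n\|_{2\to1}\le C\delta^{-1/2}$. The identities
\[
\tilde R=\sum_{i=0}^{2n-1}\zeta^{-i-1}\tilde\sfK^i+\zeta^{-2n}\tilde\sfK^n\tilde R\,\tilde\sfK^n,\qquad R=\zeta^{-1}(1+\cP B\tilde RB)
\]
now give $\|R\|_{1\to1}\le C\delta^{-2}$.

Next, let $u=(1+\delta^2-\cP)^{-1}g$. We claim that
\begin{equation}\label{eq:green}
|u(r)|\le Ce^{-c\delta r}.
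\end{equation}
Extend $g$ to an odd function on $\bbZ$ supported in $(-L,L)$. Then $u$ is the periodization of the function with Fourier transform $\hat g(p)/(1+\delta^2-e^{2\tau-2\gamma(p)})$. In a fixed narrow strip around the real axis, the denominator has two zeros modulo $2\pi$. They are $\pm ip_\delta$ with $p_\delta\asymp\delta$, and the derivative there is of order $\delta$. Since $\hat g(0)=0$, the residues are bounded. Shifting the contour gives \eqref{eq:green}.

From $g=(1+\delta^2-\cP)u$, we get
\begin{align*}
Rg&=u+R\bigl(\delta^2(1+\sfe)+\cP(B^2-1)\bigr)u,\\
R^Tg&=u+R^T\bigl(\delta^2(1+\sfe)+(B^2-1)\cP\bigr)u .
\end{align*}
By \eqref{eq:green} and $1-B^2\le\lambda r$, the vector to which $R$ is applied has $\ell^1$ norm $O(\delta)$. The vector to which $R^T$ is applied has $\ell^\infty$ norm $O(\delta^2)$. The two remaining bounds follow.
\end{proof}

\begin{proof}[Proof of (c)]
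Let $w$ be the $k$-th normalized eigenvector of $\tilde\sfK$, with $\langle f,w\rangle>0$. The residue equals $\langle g,B^{-1}w\rangle\langle g,Bw\rangle$. Let $f^\perp=f-\langle f,w\rangle w$. The other eigenvalues are at distance at least $c\delta^2$. So \eqref{eq:quasi} and the spectral theorem give $\|f^\perp\|_2\le C\delta^2$ and $\langle f^\perp,(1-\tilde\sfK)f^\perp\rangle\le C\delta^6$. By \eqref{eq:form}, $|Bf^\perp(r)|\le C\delta^3\sqrt r$. Since $\langle f,w\rangle=1+O(\delta)$ and $g$ decays exponentially,
\[
\langle g,B^{\pm1}w\rangle=\delta^{3/2}\varphi_k'(0)\sum_rrg(r)+O(\delta^{5/2}).
\]
It remains to use \eqref{eq:airy}.
\end{proof}

\begin{proof}[Proof of (d)]
The convolution kernel of $\cQ_P$ decays exponentially, uniformly in $P$. For fixed $k$, summing over paths from $r$ to $r$ therefore gives
\[
\sfK_P^k(r,r)=e^{-k\lambda r}\Bigl(\frac1{2\pi}\int_{-\pi}^\pi e^{-k\gamma_P(p)}\,\dd p+O(\lambda)+O\bigl(e^{-c\min(r,L-r)}\bigr)\Bigr).
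\]
Multiply by $\lambda$ and sum over $r$, choosing $L_0$ so that $\lambda L_0(\lambda)\to\infty$.
\end{proof}

\end{document}
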